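\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Mb}{\overline M}
\newcommand{\one}{\mathbf 1}
\newcommand{\bS}{\mathbf S}
\newcommand{\Fr}{{\rm Fr}}
\newcommand{\Gr}{{\rm Gr}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Ver}{{\rm Ver}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\ot}{\otimes}
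\newcommand{\e}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[Reciprocity and cyclotomic forms]
{A reciprocity law and cyclotomic forms of fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The absolute Galois group of $\Q$ acts in two ways on braided fusion
categories with finite braid group images: on their structure constants,
and on the configuration spaces carrying their conformal blocks. We prove
that the two actions coincide up to an explicit sign, compatibly with
\'etale algebras. It follows that a fusion category or a semisimple Hopf
algebra whose Drinfeld center has finite braid group images is defined
over a cyclotomic field. The main step is an extension of Ostrik's
Frobenius functor from symmetric to braided categories, by means of the
Artin--Schreier cover of the line.
\end{abstract}

\maketitle

\section{Introduction}

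In this paper we determine how $\Gamma:=\Gal(\Qb/\Q)$ acts on braided
fusion categories with \emph{property F}, that is, those whose braid group
representations all have finite image. We then apply the answer to fields
of definition.

Every complex fusion category has a form over a number field, and Etingof,
Nikshych and Ostrik asked whether a cyclotomic field always suffices
\cite{ENO}. Morrison and Snyder showed that Haagerup categories need not
have split cyclotomic forms \cite{MS}. Their examples have irrational
dimension, and so do not bear on Hopf algebras. Etingof and Gelaki
\cite{EG} reduced the existence of a form over a field $K$ to three
conditions. For $K=\Q^{\rm ab}$ the last two are automatic, so the problem
is to verify the first: the category must be equivalent to its conjugates
over $K$.

A braided category $\B$ with property F can be twisted by
$\sigma\in\Gamma$ in two ways. Applying $\sigma$ to the structure
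constants gives the usual conjugate ${}^\sigma\B$. Applying $\sigma$ to
the finite covers of configuration spaces defined by the braid group
representations gives the Grothendieck--Teichm\"uller twist $\sigma_*\B$,
in the sense of Drinfeld \cite{Dr}. For a single local system these
operations are unrelated. Our main result (Theorem \ref{rec}) is the
reciprocity law
$$
{}^\sigma\B\simeq(\sigma_*\B)^{\epsilon_\sigma},
$$
where the superscript indicates that the braiding is changed by a sign on
simple objects whose Frobenius--Perron dimensions are both negated by
$\sigma$. The equivalence respects connected \'etale algebras.

Two commuting actions that coincide are abelian. So $\B$ has a split
cyclotomic form. Since the law respects Lagrangian algebras, it also
reaches categories without a braiding: \emph{every fusion category, and
every semisimple Hopf algebra, whose center has property F is defined over
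a cyclotomic field} (Theorem \ref{cyc}). No structure theory of these
categories is used. Property F holds in the weakly group-theoretical case
\cite{GN}, and Naidu and Rowell conjectured that it holds whenever the
Frobenius--Perron dimension of the category is an integer \cite{NR}. We do
not prove this conjecture. Thus for arbitrary semisimple Hopf algebras the
question of cyclotomic forms is reduced to it, but not settled.

The reciprocity law is a categorical counterpart of the Galois symmetry of
modular data, and the deduction of commutativity imitates de Boer and
Goeree \cite{BG} (see also \cite{CG}). A link between that symmetry and
the Galois action on the Teichm\"uller tower was suggested by Degiovanni
\cite{De}. The closest result of a similar kind that we know is
Johnson-Freyd's theorem that conjugating a holomorphic vertex algebra by
$\sigma$ conjugates its anomalies by $\sigma^2$ \cite{JF}. Our law also
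implies that property F forces weak integrality, which was proved under
additional hypotheses in \cite{LR} and \cite{A+}.

The proof is by reduction modulo $p$. Ostrik's Frobenius functor of a
symmetric category \cite{O} is obtained by semisimplifying the action of
$\Z/p\Z$ on $X^{\ot p}$. In a braided category the usual rotation of
$X^{\ot p}$ does not give such an action compatible with tensor products.
However, in characteristic $p$ the group $\Z/p\Z$ acts freely on the line,
by translations. We therefore reduce modulo $p$ both the coefficients and
the configuration spaces, and place $p$ copies of $X$ along an orbit.
Related uses of Frobenius constructions appear in \cite{Lo}, with rotations
of the line, and in \cite{AA+}, for Yetter--Drinfeld modules.

The paper is arranged as follows. Section 2 recalls the description of
braided categories by local systems and defines the two twists. Section 3
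shows that these local systems have good reduction at $p$ for any number of
points if they do for four points. Section 4 constructs the Frobenius
functor. Section 5 proves the reciprocity law, and Section 6 derives the
results on forms.

\section{Braided categories and configuration spaces}

In this section $\Omega$ is an algebraically closed field, over which the
varieties are defined, and $\Lambda$ is a commutative ring of coefficients.
A \emph{local system} is a locally constant \'etale sheaf of finitely
generated free $\Lambda$-modules with finite monodromy. The letter $N$
denotes a sufficiently divisible integer invertible in $\Omega$. We fix
$\Qb\subset\mathbb C$.

\subsection{Limits of tame local systems.}
For a nonempty finite set $I$, let $C_I$ be the space of configurations
$(z_i)_{i\in I}$ of distinct points of $\mathbb A^1$, modulo translations.
For $|I|\ge2$ put $M_I:=C_I/\mathbb G_m=M_{0,|I|+1}$. Any difference
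$h=z_i-z_j$ gives an isomorphism $C_I\cong\mathbb G_m\times M_I$. The
Deligne--Mumford compactification $\Mb_I$ is smooth and projective over
$\Z$. Its boundary has simple normal crossings, and its components are
locally cut out by ratios of differences of the $z_i$. A local system on
$C_I$ is \emph{tame} if it is tamely ramified along the boundary of
$\mathbb P^1\times\Mb_I$. We write $\cL(z)$ for the pullback of $\cL$ by a
map $z$ to $C_I$.

\begin{definition}
Let $U$ be a smooth variety, and let $t_1,\dots,t_r$ ($r\ge0$) be
equations of smooth divisors meeting transversally along $D$. A
\emph{degeneration} is a map $z$ from the complement of these divisors to
$C_I$ such that, near $D$, each $z_i-z_j$ is a Laurent monomial in the
$t_a$ times a unit, and the induced map to $M_I$ extends to a map to
$\Mb_I$. Its \emph{leading part} consists of the map $D\to\Mb_I$ and the
restrictions of these units to $D$.
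\end{definition}

If $\cL$ is tame, $\cL(z)$ extends over $D$ after adjoining the roots
$t_a^{1/N}$. The restriction of this extension to $D$ is denoted by
$\lim\cL(z)$. The following lemma is the usual fact underlying tangential
base points.

\begin{lemma}\label{lead}
Degenerations with the same $D$ and the same leading part give canonically
isomorphic limits. These identifications are transitive and functorial in
$\cL$. They are compatible with pullbacks, with relabeling of points, and
with taking a limit one parameter at a time. The same holds for products of
spaces $C_I$.
\end{lemma}

\begin{proof}
Work over the strict henselization of $\Mb_I$ at a point, with boundary
equations $q_1,\dots,q_m$. By Abhyankar's lemma, $\cL$ is there associated
with a representation of $\mu_N^{m+1}$ and the torsor of $N$-th roots of
$h,q_1,\dots,q_m$. After adjoining the $t_a^{1/N}$, the pullback of this
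torsor extends over $D$, where it becomes the torsor of $N$-th roots of the
leading coefficients of $h,q_1,\dots,q_m$. This description of the limit
involves only the leading part. Multiplying $q_a$ by a unit multiplies its
leading coefficient by the pullback of that unit to $D$, so the resulting
identifications are independent of choices and glue. The compatibilities
hold because leading coefficients are multiplicative and can be extracted
one parameter at a time.
\end{proof}

We use these identifications without further notation. For instance,
$\cL(u)=\lim_{t\to0}\cL(t^mu)$ for every $m\in\Z$.

\subsection{Factorization structures.}
Let $\B$ be a finite direct sum of copies of the category of finitely
generated free $\Lambda$-modules. A $\B$-valued local system is a family of
local systems, one for each summand. For a surjection $\pi:I\to J$ we put
$I_j:=\pi^{-1}(j)$, and write $u+sw$ for the configuration
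$(u_{\pi(i)}+sw_i)_{i\in I}$. Its leading part as $s\to0$ depends only on
$(u,w)\in C_J\times\prod_jC_{I_j}$.

\begin{definition}
A \emph{factorization structure} on $\B$ over $\Omega$ consists of the
following data, compatible with bijections of index sets.

(i) For each $I$, a multilinear functor taking a family of objects
$X=(X_i)_{i\in I}$ to a tame $\B$-valued local system $\br X_I$ on $C_I$.
For $|I|=1$ it is the identity functor.

(ii) For each surjection $\pi:I\to J$, a natural isomorphism
$$
\gamma_\pi:\ \lim_{s\to0}\br X_I(u+sw)\longrightarrow
\br{\br X_{I_j}(w)}_J(u).
$$
If $|J|=1$ or $\pi$ is bijective, it is the identification of Lemma
\ref{lead}.

These data must be \emph{associative}: for $I\to J\to K$, the two
evaluations of $\lim_{s,t\to0}\br X_I(v+tu+tsw)$ by the isomorphisms
$\gamma$, one for each order of the limits, agree.
\end{definition}

A \emph{functor} between two such structures is a linear functor $T$ with
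natural isomorphisms $T\br X_I\cong\br{TX}_I$, equal to the identity for
$|I|=1$ and compatible with bijections and with the $\gamma_\pi$. A
\emph{commutative algebra} is an object $A$ with similarly compatible maps
$m_I$ from $\br A_I$ to the constant local system $A$.

We use the following standard description of braided categories, which is
due to Deligne (see \cite{BFS}). \emph{For $\Omega=\Qb$, factorization
structures, functors between them and commutative algebras are equivalent
to braided tensor products with finite braid group images, braided functors
and commutative algebras in the usual sense}, with units disregarded.
Indeed, by the Riemann existence theorem we may use topological local
systems and limits along positive real $s$. The definition then describes
an action on $\B$ of the fundamental groupoids of the Fulton--MacPherson
operad of the plane, and such an action is a braided structure
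\cite[Chapters 5, 6]{F}. The stalk of $\br X_I$ is $\bigotimes_iX_i$, and
the monodromy is the action of the pure braid group.

The existence of a unit is a property: it asks for an object $\one$ with
$\one\ot\one\cong\one$ such that tensoring with $\one$ is an equivalence
\cite[Chapter 2]{EGNO}. Unitality of functors and algebras is likewise a
property, and all of these are preserved by the twists below.

\subsection{The two Galois twists.}
For an automorphism $\sigma$ of $\Lambda$, let ${}^\sigma\B$ be obtained by
extension of coefficients along $\sigma$, i.e., by applying $\sigma$ to the
structure constants.

Now let $\sigma$ be an automorphism of $\Omega$. The spaces and maps in the
definition of a factorization structure are defined over $\Z$, so we may
transport the structure by $\sigma$. The result is denoted by $\sigma_*\B$.
Its local systems are given on stalks by
$$
\br X_I^\sigma(\sigma z)=\br X_I(z).
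$$
It has the same underlying linear category and the same Grothendieck ring
as $\B$. (We do not need to know in advance that it is rigid.) A
commutative algebra $A$ gives commutative algebras ${}^\sigma A$ and
$\sigma_*A$.

For $\Omega=\Lambda=\Qb$ we obtain two actions of $\Gamma$. They commute,
since one acts on the coefficients and the other on the base.

\begin{example}\label{pointed}
Let $\B$ be the pointed category of a finite abelian group with a quadratic
form $q$, and let $\sigma$ raise roots of unity to the power
$a\in\widehat\Z^\times$. Then ${}^\sigma\B$ corresponds to $q^a$. A Kummer
local system on $\mathbb G_m$ is given by a character $\chi$ of
$\mu_N(\Omega)$, and its transport by $\chi\circ\sigma^{-1}$. So
$\sigma_*\B$ corresponds to $q^{1/a}$. The two twists are equivalent by
$x\mapsto ax$, since $q(ax)^{1/a}=q(x)^a$.
\end{example}

\section{Reduction of the configuration spaces}

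Fix a prime $p$ and an embedding $\Qb\subset F:=\Qb_p$. Let $O$ be the ring
of integers of $F$ and $k=\overline{\mathbb F}_p$ its residue field. Passing
from $\Omega=\Qb$ to $\Omega=F$ does not change the categories of local
systems.

\subsection{Good local systems.}\label{good}
Let $Y$ be the complement of a relative normal crossings divisor in a
smooth projective $O$-scheme. A local system on $Y_F$ is \emph{good} if it
extends to $Y$. We need the following facts (\cite[X, XIII]{SGA1},
\cite[Appendix A]{LO}).

(1) Restriction of local systems from $Y$ to $Y_F$ is fully faithful.
Restriction from $Y$ to $Y_k$ is an equivalence onto the tame local systems.

(2) A local system whose monodromy group has order prime to $p$ is good.
The local monodromies of a good local system along the boundary have order
prime to $p$.

(3) A local system that is unramified at the generic points of $Y_k$ is
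good. (This is purity of the branch locus, applied over a discrete
valuation subring of $O$.)

Good local systems are closed under direct sums, direct summands, external
products and pullbacks. By the relative form of Abhyankar's lemma, the
limits in the definition of a factorization structure can be taken over
$O$. Hence a factorization structure over $F$ with good local systems
\emph{specializes} to one over $k$. By (1), functors between two such
structures, and homomorphisms of commutative algebras, correspond
bijectively to those of the specializations. If $\sigma\in\Gal(F/\Q_p)$
induces $\bar\sigma$ on $k$, then specialization takes $\sigma_*$ to
$\bar\sigma_*$.

\subsection{Four points suffice.}
We will need good reduction for configurations of more than $p$ points,
where the monodromy groups may well have order divisible by $p$. It is
supplied by the following version of Grothendieck's two-level principle.

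Let $\B$ be a braided fusion category over $\Lambda=k$. It is defined over
a finite field, so its braid group images are finite. Let $X$ be the direct
sum of its simple objects, and let $\V_I:=\Hom(X,\br{X,\dots,X}_I)$, a local
system on $C_{I,F}$. By \emph{the image of $P_4$} we mean the image of the
pure braid group $P_4$ in the automorphisms of $X^{\ot4}$.

\begin{proposition}\label{four}
If $\V_I$ is good for $|I|\le4$, then it is good for all $I$. In
particular, this is so if the image of $P_4$ has order prime to $p$.
\end{proposition}

\begin{proof}
The second statement follows from the first and (2). For the first we use
induction, and assume $|I|\ge5$.

By (2) for two points, there is $N$ prime to $p$ such that all double
braidings have order dividing $N$. A full twist is a product of commuting
double braidings, so its order also divides $N$. Hence so do the orders of
the local monodromies of $\V_I$ along the boundary of
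$\mathbb P^1\times\Mb_I$. The loop in $\mathbb G_m$ is central, so $\V_I$ is
a sum of external products of Kummer systems with summands of
$\V:=\V_I|_{h=1}$. It is enough to show that $\V$ is good on $M_I$.

Kawamata's covering lemma \cite[3.19]{EV} gives a finite cover
$f:Y\to\Mb_{I,O}$ with the following properties. The scheme $Y$ is smooth
and projective over $O$ with connected fibers, and $f$ is \'etale at the
generic point of $Y_k$. The reduced preimage $D=\bigcup D_a$ of the boundary
has relative simple normal crossings, and the ramification index along each
$D_a$ is divisible by $N$. (The cover is a tower of Kummer covers of degree
prime to $p$. One chooses the auxiliary branch divisors on the special fiber
by Bertini's theorem and lifts them.) Then $f^*\V$ extends to a local system
$\W$ on $Y_F$.

We claim that $\W$ is good on each $D_a$. This component lies over the
divisor where the points of a subset $S\subsetneq I$, $|S|\ge2$, collide.
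Let $J$ be obtained from $I$ by contracting $S$. Normalizing one difference
of $u\in C_J$ and one of $w\in C_S$ to be $1$, we get a chart $u+sw$ of
$\Mb_I$ in which this divisor is $s=0$. Let $\xi$ be the generic point of
$D_{a,k}$. At $\xi$, each of the functions $s$ and $h(u+sw)$ is a unit times
an $N$-th power. Adjoining $N$-th roots of these two units is \'etale over
$\xi$. By the local description in the proof of Lemma \ref{lead}, after this
extension $\W|_{D_a}$ becomes isomorphic to the pullback of
$\lim_{s\to0}\V_I(u+sw)$. By factorization, this limit is a sum of external
products of summands of $\V_J$ and $\V_S$, so it is good by induction. Thus
$\W|_{D_a}$ is unramified at $\xi$, and the claim follows from (3).

By (1), applied to the intersections of the $D_a$, these extensions glue to
a local system on the $O$-scheme $D$.

The boundary of $\Mb_I$ is the support of an ample effective divisor, in
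every characteristic. Indeed, the log canonical class is ample \cite{KT},
and it is a positive rational combination of all the boundary components. So
$D$ also supports an ample divisor. The fibers of $Y$ have dimension
$|I|-2\ge3$. By the Lefschetz theorem \cite[XII]{SGA2}, the maps
$$
\pi_1(D_k)\to\pi_1(Y_k),\qquad \pi_1(D_F)\to\pi_1(Y_F)
$$
are isomorphisms. Since $D$ and $Y$ are proper over the henselian ring $O$,
we also have $\pi_1(D)=\pi_1(D_k)$ and $\pi_1(Y)=\pi_1(Y_k)$. So our local
system on $D$ extends to $Y$. The generic fiber of this extension agrees
with $\W$ on $D_F$, and hence on $Y_F$.

Thus $\W$ is good. As $f$ is \'etale at the generic point of $Y_k$, it
follows from (3) that $\V$ is good.
\end{proof}

\section{The Frobenius functor of a braided category}

\subsection{Statement.}
Recall from \cite{O} that the semisimplification of ${\rm Rep}_k(\Z/p\Z)$ is
a symmetric fusion category $\Ver_p$ with simple objects
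$L_1=\one,L_2,\dots,L_{p-1}$. The semisimplification functor $\bS$ is
$k$-linear and symmetric monoidal. It sends the Jordan block of size $i<p$
to $L_i$, and free modules to zero. For odd $p$, the object $L_{p-1}$ is the
odd line. We will also use that
\begin{equation}\label{triv}
\text{the action of any $g\in\Z/p\Z$ on a module is sent by $\bS$ to the
identity.}
\end{equation}
This holds because $g-1$ is nilpotent on each Jordan block and
${\rm End}(L_i)=k$.

Let $\varphi$ be the automorphism $x\mapsto x^p$ of $k$, and let
$\sigma\in\Gal(F/\Q_p)$ be any element inducing it.

\begin{theorem}\label{frob}
Let $\B$ be a braided fusion category over $k$ satisfying the hypothesis of
Proposition \ref{four}. There is a $k$-linear braided monoidal functor
$$
\Fr:\ {}^\varphi\B\longrightarrow\sigma_*\B\boxtimes\Ver_p
$$
with the following properties:

(i) $\Fr(X)=\bS(X^{\ot p})$ for a certain action of $\Z/p\Z$ on
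$X^{\ot p}$.

(ii) For every commutative algebra $A$ in $\B$ there is a unital algebra
homomorphism $\mu:\Fr({}^\varphi A)\to\sigma_*A\boxtimes\one$.
\end{theorem}

Here $\bS$ is applied to the multiplicity spaces of simple objects. For
symmetric $\B$ the hypothesis is vacuous, $\sigma_*\B=\B$, and the
construction gives the functor of \cite{O}.

The proof occupies the rest of this section. By Section 3 we may specialize
to $\Omega=k$, and replace $\sigma_*$ by $\varphi_*$. Coordinatewise $p$-th
power is a universal homeomorphism of $C_I$, and the transported structure is
characterized by
$$
\br X^\varphi_I(\eta^p)=\br X_I(\eta).
$$
We extend the brackets to $\B\boxtimes\Ver_p$ using the symmetric structure of
$\Ver_p$. If the objects $X_i$ carry actions of $\Z/p\Z$, then, for the
diagonal action,
\begin{equation}\label{mon}
\bS\br X_I=\br{\bS X}_I.
\end{equation}
The functor $\bS$ is applied to local systems stalkwise, so it commutes with
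pullbacks and limits.

\subsection{Definition of the functor.}
Let $\wp(y):=y^p+y$ and $G:=\ker\wp\cong\Z/p\Z$. Let $\widetilde C_I$ be the
space of configurations $y$, modulo translations, with $y_i-y_j\notin G$ for
$i\ne j$. Then $\wp:\widetilde C_I\to C_I$ is an \'etale Galois cover with
group $G^I/G$, where $G$ is embedded diagonally. Consider the map
$$
\widetilde C_I\to C_{I\times G},\qquad
y\mapsto y+G:=(y_i+g)_{(i,g)\in I\times G}.
$$
Given objects $X_i$, place $X_i$ at all the points $(i,g)$, and put
$$
\widetilde\cN_I(X):=\br X_{I\times G}(y+G).
$$
Translating $y$ by an element of $G^I$ relabels the points of $y+G$. So
$\widetilde\cN_I(X)$ is $G^I$-equivariant. The diagonal $G$ acts trivially on
the base, and we apply $\bS$ with respect to this action. By (\ref{triv}), the
result is $G^I/G$-equivariant. It therefore descends to a local system
$\cN_I(X)$ on $C_I$, with values in $\B\boxtimes\Ver_p$, which is functorial
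in the $X_i$.

For $|I|=1$ we obtain a functor $\Fr:\B\to\B\boxtimes\Ver_p$ satisfying (i),
with $\Fr(\one)=\one$. We have $\Fr(cf)=c^p\Fr(f)$ for $c\in k$. In the
expansion of $\br{f+f',\dots,f+f'}_G$ the mixed terms form free $G$-orbits.
Their sum factors through a free module and is killed by $\bS$. So $\Fr$ is
additive, and is a $k$-linear functor on ${}^\varphi\B$.

The tensor structure will come from comparing $\cN_I(X)$ when the points are
close together and when they are far apart. In the next two subsections we fix
a surjection $\pi:I\to J$. We work with representatives of $u$ and $w$ modulo
translations. The resulting morphisms of local systems descend to
$C_J\times\prod_jC_{I_j}$, since the groups of translations are connected.

\subsection{Colliding points.}
Let $\wp(y)=u$. Since $\wp$ is \'etale with derivative $1$, on an \'etale
neighborhood of $s=0$ there are functions $\delta_i=sw_i+O(s^p)$ with
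$\wp(\delta_i)=sw_i$. Then $(y_{\pi(i)}+\delta_i)$ lifts $u+sw$. The
configuration
$$
(y_{\pi(i)}+g+\delta_i)_{(i,g)}
$$
has the same leading part as $(y+G)+sw$. Factorization along
$I\times G\to J\times G$ therefore identifies the limit of
$\widetilde\cN_I(X)$ with $\widetilde\cN_J(\br X_{I_j}(w))$, equivariantly
under $G^J$. Applying $\bS$ and descending, we get an isomorphism
$$
\alpha_\pi:\ \lim_{s\to0}\cN_I(X)(u+sw)\longrightarrow
\cN_J\bigl(\br X_{I_j}(w)\bigr)(u).
$$
Part of this statement is that the limit exists, i.e., that the local system
extends over $s^{1/N}=0$.

\subsection{Separating points.}
Now consider the family $\e^{-p}u+w$ as $\e\to0$. Let $U$ be a neighborhood of
$\e=0$ in the space with coordinates $(u,w,\e^{1/N})$. Let $\widetilde U\to U$
be the finite cover with coordinates $(\eta,v,\e^{1/N})$, where
$$
u_j=\eta_j^p+\e^{p-1}\eta_j,\qquad w_i=\wp(v_i).
$$
Both varieties are smooth. The group $H:=G^J\times G^I$ acts on $\widetilde U$
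by $(\eta,v)\mapsto(\eta+\e b,v+c)$, and $U=\widetilde U/H$. The stabilizer of
a point is trivial if $\e\ne0$, and is $G^J$ if $\e=0$.

For $\e\ne0$ the configuration $y_i=\e^{-1}\eta_{\pi(i)}+v_i$ lifts
$\e^{-p}u+w$, and
$$
y+G=\e^{-1}\bigl(\eta+\e(v+G)\bigr).
$$
This has the same leading part as $\eta+\e(v+G)$. So the pullback of
$\widetilde\cN_I(X)$ extends to an $H$-equivariant local system on
$\widetilde U$. By factorization along $I\times G\to J$, its restriction to
$\e=0$ is
\begin{equation}\label{far}
\br{\widetilde\cN_{I_j}(X)(v)}_J(\eta).
\end{equation}
An element $b\in G^J$ acts by the relabeling
$(i,g)\mapsto(i,g+b_{\pi(i)})$. On (\ref{far}), this is the action of $b_j$, as
an element of the diagonal $G$, on the $j$-th argument. By (\ref{mon}) and
(\ref{triv}), it becomes trivial after applying $\bS$.

Thus, after applying $\bS$, all stabilizers act trivially on stalks, and the
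extended local system descends to $U$. On $\e=0$ we have $u=\eta^p$, and the
action of $G^I$ is the descent datum defining the $\cN_{I_j}(X)$. We conclude
that the following limit exists, and obtain an isomorphism
$$
\beta_\pi:\ \lim_{\e\to0}\cN_I(X)(\e^{-p}u+w)\longrightarrow
\br{\cN_{I_j}(X)(w)}_J^\varphi(u).
$$
In other words, semisimplification removes the wild ramification of the
Artin--Schreier cover at infinity.

\subsection{The tensor structure.}
Consider the local system $\cN_I(X)(tu)$ on $\mathbb G_m\times C_I$, and adjoin
$t^{1/N}$. It extends over $t=0$, by the construction of $\alpha$ for the map
from $I$ to a point. It extends over $t=\infty$ by the construction of
$\beta_{\rm id}$, because the substitution $t=\e^{-p}$ is a universal
homeomorphism. A local system on $\mathbb P^1\times C_I$ is constant along
$\mathbb P^1$. Hence $\cN_I(X)\cong\Fr\br X_I$, and in particular
\emph{$\cN_I(X)$ is tame}.

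So Lemma \ref{lead} applies to $\cN_I(X)$, and the two limits just used give
natural isomorphisms
$$
\Fr\br X_I\xleftarrow{\ a_I\ }\cN_I(X)\xrightarrow{\ b_I\ }
\br{\Fr X}^\varphi_I .
$$
Put $\tau_I:=b_Ia_I^{-1}$. These isomorphisms are compatible with bijections,
and equal the identity for $|I|=1$. It remains to check compatibility with
factorization.

The families $u+sw$ and $\e^{-p}u+w$ have the same leading part, so
$\alpha_\pi$ and $\beta_\pi$ have the same source $\Phi$. Write $\lim a_I$ and
$\lim b_I$ for the maps induced on $\Phi$.

\begin{lemma}\label{three}
The following hold:

(a) $\Fr(\gamma_\pi)\circ\lim a_I=a_J\circ\alpha_\pi$.

(b) $b_J\circ\alpha_\pi=\br{a_{I_j}}^\varphi_J\circ\beta_\pi$.

(c) $\br{b_{I_j}}^\varphi_J\circ\beta_\pi=\gamma^\varphi_\pi\circ\lim b_I$.
\end{lemma}

\begin{proof}
In each case we use a two-parameter degeneration $x$ in $C_I$ with the same
leading part as $u+sw$. By Lemma \ref{lead}, the double limit of $\cN_I(X)(x)$
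is $\Phi$, in either order of the limits. The two sides of the identity are the
evaluations of this limit in the two orders. Equality can be checked on a cover
on which $x=\wp(y)$. There it is obtained by applying $\bS$ to an instance of
associativity for $\br X_{I\times G}(y+G)$, as follows.

(a) Take $x=t(u+sw)$, and lift it by the local inverse of $\wp$ at $0$. Then
$y+G$ has the same leading part as $(g+tu_{\pi(i)}+tsw_i)$. Letting $t\to0$
first gives $a_I$, followed by $\Fr(\gamma_\pi)$. Letting $s\to0$ first gives
$\alpha_\pi$, followed by $a_J$. These agree by associativity for
$I\times G\to J\times G\to G$.

(b) Take $x=\e^{-p}u+sw$ and $y_i=\e^{-1}\eta_{\pi(i)}+\delta_i$, with $\eta$
and $\delta$ as above. Then $y+G$ has the same leading part as
$(\eta_{\pi(i)}+\e g+\e sw_i)$. Letting $s\to0$ first gives $\alpha_\pi$,
followed by $b_J$. Letting $\e\to0$ first gives $\beta_\pi$, followed by the
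$a_{I_j}$. These agree by associativity for $I\times G\to J\times G\to J$.

(c) Take $x=(\e t)^{-p}u+\e^{-p}w$ and
$y_i=(\e t)^{-1}\eta_{\pi(i)}+\e^{-1}\xi_i$, where now
$$
u=\eta^p+(\e t)^{p-1}\eta,\qquad w=\xi^p+\e^{p-1}\xi.
$$
Then $y+G$ has the same leading part as $(\eta_{\pi(i)}+t\xi_i+t\e g)$. Letting
$t\to0$ first gives $\beta_\pi$, with parameter $\e t$ and $v=\e^{-1}\xi$,
followed by the $b_{I_j}$. For the other order, note that
$\eta':=t^{-1}\eta+\xi$ satisfies
$$
(\eta')^p+\e^{p-1}\eta'=t^{-p}u+w.
$$
So letting $\e\to0$ first gives $b_I$, with target
$\br{\Fr X}_I(t^{-1}\eta+\xi)$, and the remaining limit is
$\gamma^\varphi_\pi$. These agree by associativity for $I\times G\to I\to J$.
\end{proof}

Applying (a), (b) and (c) in turn, we find
\begin{align*}
\br{\tau_{I_j}}^\varphi_J\circ\tau_J\circ\Fr(\gamma_\pi)\circ\lim a_I
&=\br{\tau_{I_j}}^\varphi_J\circ b_J\circ\alpha_\pi\\
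&=\br{b_{I_j}}^\varphi_J\circ\beta_\pi
=\gamma^\varphi_\pi\circ\lim b_I .
\end{align*}
Therefore
$\br{\tau_{I_j}}^\varphi_J\circ\tau_J\circ\Fr(\gamma_\pi)
=\gamma^\varphi_\pi\circ\lim\tau_I$. This says that $(\Fr,\tau)$ is a functor
of factorization structures.

\subsection{Commutative algebras.}
Let $A$ be a commutative algebra. The multiplication $m_{I\times G}$ gives a
$G^I$-invariant map $\widetilde\cN_I(A)\to A$, and hence a map
$\mu_I:\cN_I(A)\to A\boxtimes\one$. Let $\mu:\Fr(A)\to A\boxtimes\one$ be this
map for $|I|=1$. Compatibility of multiplication with factorization along
$I\times G\to G$ and along $I\times G\to I$ gives
$$
\mu\circ\Fr(m_I)\circ a_I=\mu_I=m_I^\varphi\circ\br\mu^\varphi_I\circ b_I .
$$
So $\mu$ is multiplicative. It is natural in $A$ and is an isomorphism for
$A=\one$, so it is unital. Lifting from $\Omega=k$ to $\Omega=F$ as in
Subsection \ref{good} completes the proof of Theorem \ref{frob}. \qed

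\section{The reciprocity law}

\subsection{Statement and examples.}
We write $d$ for the Frobenius--Perron dimension. Given a $\Z/2\Z$-grading
$\epsilon$ of a braided category $\B$, let $\B^\epsilon$ be the same monoidal
category with the braiding of any two odd objects multiplied by $-1$. Recall
that an algebra $A$ is \emph{\'etale} if it is commutative and separable, and
\emph{connected} if $\dim\Hom(\one,A)=1$.

\begin{theorem}\label{rec}
Let $\B$ be a braided fusion category over $\Qb$ with property F, and let
$\sigma\in\Gamma$.

(i) There is a permutation $X\mapsto X^\sigma$ of the simple objects,
preserving $d$, and there are signs $\epsilon_\sigma(X)$, such that
$$
\sigma(\lambda(X))=\epsilon_\sigma(X)\lambda(X^\sigma)
$$
for every ring homomorphism $\lambda:\Gr(\B)\to\Qb$. In particular,
$\epsilon_\sigma(X)=\sigma(d(X))/d(X)$. These signs define a $\Z/2\Z$-grading
of $\B$.

(ii) There is a braided equivalence
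${}^\sigma\B\to(\sigma_*\B)^{\epsilon_\sigma}$ sending $X$ to $X^\sigma$.

(iii) Let $A_1,\dots,A_r$ be connected \'etale algebras in $\B$. Then they are
even, and the equivalence can be chosen to send each algebra ${}^\sigma A_i$ to
an algebra isomorphic to $\sigma_*A_i$.
\end{theorem}

Note that the permutation and the signs depend only on $\sigma$ and the based
ring $\Gr(\B)$, since the characters $\lambda$ separate its elements. Note also
that (i) gives $d(X)^2\in\Z$ for simple $X$.

\begin{example}
The sign is necessary. Braided Ising categories, with
$X\ot X=\one\oplus\psi$, are classified by the eigenvalue $\zeta$ of the
braiding on $\one\subset X\ot X$, which is a primitive $16$-th root of unity
\cite[Appendix B]{DGNO}. In the notation of Example \ref{pointed}, the two
twists have eigenvalues $\zeta^a$ and $\zeta^{1/a}$. These are equal if
$a\equiv\pm1$ modulo $8$, and opposite otherwise. The second case is exactly
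the one in which $\sigma$ negates $d(X)=\sqrt2$.
\end{example}

\subsection{Proof of Theorem \ref{rec}.}
\emph{Step 1. Choice of primes.} Write the structure constants of $\B$ and of
the $A_i$ in a ring $R=\mathcal O_E[1/M]$, where $E$ is a Galois number field.
Enlarging $M$, we may assume that all reductions of $\B$ are braided fusion
categories, and that the reductions of the $A_i$ are connected and \'etale. The
local systems of $\B$ have coefficients in $R$. So $\sigma_*\B$ and the
$\sigma_*A_i$ are defined over $R$, and their formation commutes with reduction
of coefficients.

The associativity constraint, the braiding and the multiplications are
determined by the factorization data with $|I|\le3$. These involve finitely many
finite covers, which are defined, together with their deck transformations, over
a Galois number field $L\supset E$. Hence $(\sigma_*\B,\sigma_*A_i)$ depends only
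on $\sigma|_L$, up to an equivalence over $R$ fixing the simple objects. We may
assume that $L$ contains the values of all characters of $\Gr(\B)$.

By the Chebotarev theorem there are infinitely many primes $p$, unramified in
$L$, with an embedding $\Qb\subset\Qb_p$ under which a Frobenius element
restricts to $\sigma|_L$. We discard those dividing $2M$ or the order of the
image of $P_4$. For each remaining prime, Theorem \ref{frob} gives a braided
functor
$$
\Fr:\ ({}^\sigma\B)_k\longrightarrow(\sigma_*\B)_k\boxtimes\Ver_p,
$$
where the subscript denotes reduction of coefficients. The induced homomorphism
of based rings preserves Frobenius--Perron dimensions
\cite[Section 3.3]{EGNO}.

\emph{Step 2. Only $L_1$ and $L_{p-1}$ occur.} Let $X$ be simple, and write
$\Fr(X)=\bigoplus_iY_i\boxtimes L_i$. Then
$$
d(X)=\sum_id(Y_i)\,d(L_i),\qquad
d(L_i)=\frac{\sin(\pi i/p)}{\sin(\pi/p)}\in\Q(\zeta_p).
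$$
For $1<i<p-1$ the number $d(L_i)$ is an algebraic unit greater than $1$, so it
is irrational. It is the largest of its conjugates, and hence exceeds their
average. Since $p$ is unramified in $L$, we have
$\Gal(L(\zeta_p)/L)=\Gal(\Q(\zeta_p)/\Q)$. Averaging the equation over this
group, which fixes $d(X)$ and the $d(Y_i)$, shows that $Y_i=0$ for $1<i<p-1$.
Thus
$$
\Fr(X)=(X^+\boxtimes\one)\oplus(X^-\boxtimes L_{p-1}),\qquad
d(X^+)+d(X^-)=d(X).
$$
There are finitely many possibilities for the classes of the $X^\pm$. Passing to
an infinite set of primes, we may assume that they do not depend on $p$.

\emph{Step 3. Simple objects go to simple objects.} Define an additive
endomorphism $\psi$ of $\Gr(\B)$ by $\psi(X):=X^+-X^-$. Counting dimensions of
Jordan blocks in Theorem \ref{frob}(i) gives $\psi(X)\equiv X^p$ modulo $p$. So
for every character $\lambda$,
$$
\lambda(\psi(X))\equiv\lambda(X)^p\equiv\sigma(\lambda(X))
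$$
modulo the chosen prime of $L$ over $p$. As this holds for infinitely many $p$,
we get $\lambda\circ\psi=\sigma\circ\lambda$. Hence $\psi$ has finite order.

Give $\Gr(\B)\ot\mathbb R$ the norm $\|\sum c_XX\|:=\sum|c_X|d(X)$. By Step 2,
$\psi$ does not increase this norm. Having finite order, it is an isometry, and
permutes the vertices $\pm X/d(X)$ of the unit ball. It is also an automorphism
of the lattice $\Gr(\B)$. Therefore $\psi(X)=\epsilon_\sigma(X)X^\sigma$ for a
sign $\epsilon_\sigma(X)$ and a permutation $X\mapsto X^\sigma$ preserving $d$.
Comparing dimensions, we get $X^+\oplus X^-=X^\sigma$.

Thus $\Fr(X)$ is $X^\sigma\boxtimes\one$ or $X^\sigma\boxtimes L_{p-1}$,
according to the sign. Since $\Fr$ is monoidal, the signs form a grading, which
proves (i). We have $\epsilon_\sigma(X^\sigma)=\epsilon_\sigma(X)$, and
$L_{p-1}$ is the odd line. So $\Fr$ is fully faithful, and its image is a copy of
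$(\sigma_*\B)_k^{\epsilon_\sigma}$. This is (ii) modulo $p$.

\emph{Step 4. Algebras.} A connected separable algebra has no nonzero proper
ideals. The image of $\Fr$ is closed under subobjects, so the same is true of
$\Fr({}^\sigma A_i)$. Hence the unital homomorphism
$\mu:\Fr({}^\sigma A_i)\to\sigma_*A_i\boxtimes\one$ is injective. Its source and
target have the same Frobenius--Perron dimension, so it is an isomorphism. This
shows that $A_i$ is even, and gives (iii) modulo $p$.

\emph{Step 5. Return to characteristic zero.} A braided equivalence
${}^\sigma\B\to(\sigma_*\B)^{\epsilon_\sigma}$ inducing $X\mapsto X^\sigma$,
together with isomorphisms of the algebras, is a solution of a finite system of
polynomial equations over $R$. We have found solutions in infinitely many
characteristics. By the Nullstellensatz there is a solution over $\Qb$. \qed

\section{Cyclotomic forms}

Let $K:=\Q^{\rm ab}$ and $\Gamma_K:=\Gal(\Qb/K)$. By the Kronecker--Weber
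theorem, $K$ is the union of the cyclotomic fields.

\subsection{Both Galois actions are abelian.}
Fix a based ring and $r\ge0$. Let $\mathcal X$ be the set of equivalence classes
of tuples $(\B,A_1,\dots,A_r)$ as in Theorem \ref{rec}, with $\Gr(\B)$ identified
with this ring. Equivalences are required to respect the identification.

\begin{corollary}\label{ab}
Both actions of $\Gamma$ on $\mathcal X$ factor through $\Gal(K/\Q)$.
\end{corollary}

\begin{proof}
Write $c(\sigma)$ and $g(\sigma)$ for the operations $\B\mapsto{}^\sigma\B$ and
$\B\mapsto\sigma_*\B$. Let $e(\sigma)$ be the change of braiding by
$\epsilon_\sigma$, combined with renaming $X^\sigma$ as $X$. It depends only on
the based ring, and commutes with all $c(\tau)$ and $g(\tau)$. Theorem \ref{rec}
says that
$$
c(\sigma)=e(\sigma)g(\sigma)
$$
on $\mathcal X$. The right side commutes with every $c(\tau)$, hence so does
$c(\sigma)$. In the same way, $g(\sigma)=e(\sigma)^{-1}c(\sigma)$ commutes with
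every $g(\tau)$. Stabilizers are open by Step 1 above, so they contain the
closure $\Gamma_K$ of the commutator subgroup.
\end{proof}

By Belyi's theorem, $\Gamma$ acts faithfully on finite covers of $M_{0,4}$. So
the statement about $\sigma_*$ is a strong restriction on the covers that arise
from fusion categories.

\subsection{Descent to $\Q^{\rm ab}$.}
The following lemma says that over $K$ only the first of the three conditions of
\cite[Section 3]{EG} matters.

\begin{lemma}\label{desc}
Let $\C$ be a fusion category, a braided fusion category, or a semisimple Hopf
algebra over $\Qb$. If ${}^\sigma\C\simeq\C$ for all $\sigma\in\Gamma_K$, then
$\C$ has a form over a cyclotomic field. In the case of a category, the form can
be taken split if the equivalences can be chosen to fix the classes of simple
objects.
\end{lemma}

\begin{proof}
The group $\Gamma_K$ has cohomological dimension at most $1$, so it is
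projective, and ${\rm Br}(K)=0$ \cite[I.5.9, II.3.3]{S}.

Consider the group of isomorphism classes of pairs $(\sigma,\Phi)$, where
$\sigma\in\Gamma_K$ and $\Phi:{}^\sigma\C\to\C$ is an equivalence. For the last
statement, use only those $\Phi$ that fix the classes of simple objects. This
group surjects onto $\Gamma_K$. The kernel is finite, by Ocneanu rigidity
\cite[Section 2]{ENO} for categories and by \cite{R} for Hopf algebras. Since
$\C$ is defined over a number field, the group is profinite. By projectivity, the
surjection has a continuous section.

For a Hopf algebra this section is a descent datum. For a category, the remaining
obstruction of \cite[Subsection 3.4]{EG} lies in
$H^3(\Gamma_K,{\rm Aut}_\ot({\rm Id}_\C))$, which vanishes because the
coefficients are finite. All these data come from a finite Galois extension of
$K$, so \cite[Proposition 3.5]{EG} gives a form over $K$. If $\Gamma_K$ fixes the
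classes of simple objects, the endomorphism algebras of the simple objects of the
form are central division algebras over $K$, and hence equal $K$. Finally, a form
over $K$ has finitely many structure constants, so it is defined over a
cyclotomic field.
\end{proof}

\subsection{Fusion categories and Hopf algebras.}
Complex fusion categories, braided fusion categories and semisimple Hopf algebras
are defined over $\Qb$ \cite{ENO}, so the next theorem applies to them as well.

\begin{theorem}\label{cyc}
The following hold over $\Qb$:

(i) A braided fusion category with property F has a split braided form over a
cyclotomic field.

(ii) A fusion category $\C$ whose center has property F has a form over a
cyclotomic field. If $\Gr(\C)$ is commutative, the form can be taken split.

(iii) A semisimple Hopf algebra $H$ such that ${\rm Rep}\,D(H)$ has property F
has a form over a cyclotomic field.
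\end{theorem}

\begin{proof}
Part (i) follows from Corollary \ref{ab} with $r=0$ and Lemma \ref{desc}.

(ii) Let $\cZ$ be the center of $\C$, let ${\rm Ind}:\C\to\cZ$ be the right
adjoint of the forgetful functor, and let $A:={\rm Ind}(\one)$. Then $A$ is a
connected \'etale algebra, and $\C$ is tensor equivalent to the category $\cZ_A$
of $A$-modules. Under this equivalence the forgetful functor becomes the free
module functor \cite[Section 3]{DMNO}.

Let $\sigma\in\Gamma_K$. By Corollary \ref{ab}, there is a braided equivalence
$\Psi:{}^\sigma\cZ\to\cZ$ fixing the classes of simple objects and sending
${}^\sigma A$ to $A$. It induces a tensor equivalence $\Phi:{}^\sigma\C\to\C$, so
Lemma \ref{desc} gives a form.

The functors $\Psi$ and $\Phi$ intertwine the forgetful functors, and hence their
adjoints. So ${\rm Ind}(\Phi(X))\cong{\rm Ind}(X)$ for simple $X$. The class of
${\rm Ind}(X)$ in $\Gr(\C)$ is $\sum_YYXY^*$, where $Y$ runs over the simple
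objects. If $\Gr(\C)$ is commutative, this is $X\sum_YYY^*$. Multiplication by
$\sum_YYY^*$ is positive definite, hence injective. So $\Phi(X)\cong X$, and the
form can be taken split.

(iii) Let $\C:={\rm Rep}\,H$, and let $\mathcal M$ be the module category of rank
one given by the fiber functor. Equivalence classes of indecomposable semisimple
$\C$-module categories are in natural bijection with isomorphism classes of
Lagrangian algebras in $\cZ$ \cite[Proposition 4.8]{DMNO}. Let $A'$ correspond to
$\mathcal M$.

By Corollary \ref{ab} with $r=2$, we can choose $\Psi$ to send ${}^\sigma A'$ to
$A'$ as well. The equivalence of centers induced by $\Phi$ is isomorphic to
$\Psi$, so $\Phi$ carries ${}^\sigma\mathcal M$ to $\mathcal M$. That is, $\Phi$
intertwines the fiber functors. By Tannakian reconstruction,
${}^\sigma H\cong H$ as Hopf algebras, and Lemma \ref{desc} applies.
\end{proof}

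\begin{corollary}
If the conjecture of Naidu and Rowell \cite{NR} holds, then every complex fusion
category of integer Frobenius--Perron dimension, and every complex semisimple
Hopf algebra, is defined over a cyclotomic field.
\end{corollary}

\begin{proof}
The center has dimension $d(\C)^2\in\Z$, so the conjecture gives it property F.
\end{proof}

\end{document}
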